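\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Self-similar expansion into vacuum for the ionic Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A plasma of kinetic ions and Boltzmann electrons that fills a half-space is expected to expand into vacuum along a self-similar rarefaction wave, as predicted by Gurevich, Pariiskaya and Pitaevskii in 1966. We prove this prediction for a reservoir of cold ions. Every finite-energy solution converges to the wave as $t\to\infty$, at a logarithmic rate, and the ion velocities acquire the predicted exponential distribution. No smallness, smoothness, planar symmetry or dissipation is assumed. For a warm reservoir, the solution stays near the wave for all large times, with an error that vanishes with the ion temperature. The proof uses a modulated energy in which the electrons are a separate species. Its Gr\"onwall estimate is exactly critical, and the missing decay comes from the positivity of the ion charge. We also construct global solutions to which the theorem applies, in dimensions one to three.
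\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of a plasma that is released into vacuum. The model is the ionic Vlasov--Poisson system
\begin{equation}\label{VP}
\begin{cases}
\p_t f+v\cdot\nabla_x f-\nabla\Phi\cdot\nabla_v f=0,\qquad x\in\Omega:=\R\times\T^{d-1},\quad v\in\R^d,\\
-\Delta\Phi=\rho-e^{\Phi},\qquad \rho=\int f\,dv .
\end{cases}
\end{equation}
The unknown $f$ is the ion distribution, and $n:=e^\Phi$ is the density of the massless electrons. Lengths are measured in Debye lengths, and $\T=\R/\ell\Z$ with $\ell>0$ arbitrary. We write $x=(x_1,x')$ and $\nabla=(\p_1,\nabla')$, and we normalize the measure of $\T^{d-1}$ to one.

There is vacuum at $x_1=+\infty$. At $x_1=-\infty$ there is a reservoir of ions with distribution
\[
M_\kappa(v)=(2\pi\kappa)^{-d/2}e^{-|v|^2/2\kappa}\quad(0<\kappa\le1),\qquad M_0=\delta_{v=0},
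\]
where $\kappa$ is the ratio of the ion and electron temperatures. The basic initial datum is the step $\mathbf 1_{x_1<0}M_\kappa(v)$.

Let us recall what is expected when $\kappa=0$. At time $t$ the flow varies over distances of order $t$, which suggests dropping $\Delta\Phi$ and setting $\rho=e^\Phi$. Cold ions then obey the isothermal Euler equations, whose self-similar solution with step data has velocity $ue_1$ and density $\bar\rho$ given by
\begin{equation}\label{wave}
u(t,x)=\Big(1+\frac{x_1}{t}\Big)_+,\qquad \bar\rho(t,x)=e^{-u(t,x)} .
\end{equation}
In particular, about $te^{-V}$ ions per unit area should be faster than a given speed $V$. This picture goes back to Gurevich, Pariiskaya and Pitaevskii \cite{GPP}; see also \cite{AA}. It is the standard model of ion acceleration from laser-heated targets. Its validity has been examined numerically and by formal asymptotics in \cite{CAA,Den,SS,Mora}. These studies also show where it fails: quasineutrality is lost at an ion front near $u=2\log t$, ahead of which there are only electrons. Moreover, smooth cold flows can break down in finite time \cite{SS,BCK}.

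The rigorous theory has not reached this problem. Han-Kwan \cite{HK}, extending the method of Brenier \cite{Bre}, derived the isothermal Euler equations from \eqref{VP} for well-prepared data and smooth limiting flows, on finite time intervals. Duan and Liu \cite{DL1,DL2} proved the stability of rarefaction waves in plasmas with viscosity or collisions, for small perturbations and away from vacuum. Recently, Wang and Yu \cite{WY} proved finite-time stability of a smooth expanding wave for the warm-ion Euler--Poisson system, uniformly in the Debye length. They note that a centered wave lies outside their framework. To our knowledge, convergence to \eqref{wave} was open even for the step datum in one dimension.

We prove this convergence for all finite-energy solutions, in any dimension. Our starting point is the modulated energy of Choi, Koo and Song \cite{CKS}, who treat the Boltzmann electrons as a second species, with $e^\Phi$ as the convex unknown and with reference quantities of its own.

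\subsection{Finite-energy solutions and related notions}

Let $P(p|q)=p\log(p/q)-p+q$. For a density $\sigma>0$ and a speed $b\in\R$, the relative free energy density of the ions is
\[
\cK(f|\sigma,b)=\kappa\int P\big(f\,\big|\,\sigma M_\kappa(v-be_1)\big)\,dv\quad(\kappa>0),\qquad
\cK(f|\sigma,b)=\frac12\int|v-be_1|^2f\,dv\quad(\kappa=0).
\]
The system formally conserves the energy
\begin{equation}\label{energy}
\cE=\int_\Omega\Big(\cK(f|1,0)+\frac12|\nabla\Phi|^2+P(n|1)-(1+\kappa)\mathbf 1_{x_1>0}\Big)dx ,
\end{equation}
in which the last term removes the contribution of the vacuum. With $j=\int vf\,dv$, the balance laws of mass and momentum read
\begin{equation}\label{balance}
\p_t\rho+\nabla\cdot j=0,\qquad
\p_tj+\nabla\cdot\Big(\int v\otimes v\,f\,dv+\mathsf R+\Big(n+\frac12|\nabla\Phi|^2\Big)\mathbb I-\nabla\Phi\otimes\nabla\Phi\Big)=0 .
\end{equation}
For classical solutions $\mathsf R=0$. We allow a nonnegative $\mathsf R$, to account for the loss of second moments in weak limits. It is convenient to start the clock at $t=1$.

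\begin{definition}\label{def}
A \emph{state} is a pair $(f,\Phi)$ with the following properties. The distribution $f\ge0$ is a measure, and a function if $\kappa>0$. The potential satisfies $\Phi\in H^1_{\rm loc}$, $e^\Phi\in L^1_{\rm loc}$, and $\eqref{VP}_2$ in distributions. The density in \eqref{energy} is integrable, and
\begin{equation}\label{mom}
\|\nabla\Phi\|_{L^2(\Omega)}+\iint_{x_1>a}(1+x_1^2+|v|^2)f\,dx\,dv<\infty\qquad\text{for all }a\in\R .
\end{equation}
A \emph{finite-energy solution} is a measurable family of states $(f(t),\Phi(t))_{t\ge1}$ such that:
\begin{enumerate}[(i)]
\item the quantities \eqref{mom} are locally bounded in $t$, and $\rho,j$ are weakly continuous in $t$;
\item \eqref{balance} holds in distributions, where $\mathsf R(t)$ is a positive semidefinite matrix of measures whose mass on each $\{x_1>a\}$ is locally bounded in $t$;
\item $\sup_{t\ge1}\cE(t)<\infty$.
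\end{enumerate}
\end{definition}

The Vlasov equation enters only through \eqref{balance} and the energy bound. So the definition also covers cold fluids, and ion collisions that conserve mass and momentum without increasing the free energy.

\subsection{Main result I: convergence to the self-similar wave}

The electrons need their own reference profile. Put $u_*=2\log t$ and
\begin{equation}\label{w}
\bar n=e^{-w},\qquad
w=\begin{cases}u,&u\le u_*,\\ u_*+2\log\big(1+\frac12(u-u_*)\big),&u\ge u_*.\end{cases}
\end{equation}
Then $0\le w\le u$, so every term of the \emph{modulated energy}
\[
\cH(t)=\int_\Omega\Big(\cK(f|\bar\rho,u)+\frac12|\nabla(\Phi+w)|^2+P(n|\bar n)+(u-w)\rho\Big)dx
\]
is nonnegative. The wave \eqref{wave} has mass and kinetic energy equal to $t$ in the fan $\{x_1>-t\}$. Convergence therefore means $\cH(t)=o(t)$.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $\kappa\in[0,1]$. Let $(f,\Phi)$ be a finite-energy solution, and put $H_*=\cH(1)+\sup_t\cE(t)-\cE(1)$. Then $H_*<\infty$, and
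\begin{equation}\label{main}
\frac{\cH(t)}t\le C\Big(\sqrt\kappa+\frac{1+H_*}{\log(et)}\Big)\qquad\text{for all }t\ge1,
\end{equation}
where $C$ depends only on $d$ and $\ell$. Set $\varepsilon(t)=\sqrt\kappa+1/\log(et)$ and fix $A\ge1$. The following hold, with constants that also depend on $A$ and $H_*$.
\begin{enumerate}[(i)]
\item \textbf{Electron density and electric field}:
\[
\frac1t\int_{x_1>-At}|e^\Phi-\bar\rho|\,dx\le C\sqrt{\varepsilon(t)},\qquad \frac1t\int_\Omega|\nabla\Phi|^2dx\le C\varepsilon(t).
\]
\item \textbf{Ion velocity and density}: for every Lipschitz $\zeta$ that vanishes on $(-\infty,-A]$ and is constant on $[A,\infty)$,
\[
\frac1t\iint_{x_1>-At}|v-ue_1|^2f\,dx\,dv\le C\varepsilon(t),\qquad
\frac1t\Big|\int_\Omega\zeta\Big(\frac{x_1}t\Big)(\rho-\bar\rho)\,dx\Big|\le C_\zeta\sqrt{\varepsilon(t)} .
\]
\item \textbf{The cold case ($\kappa=0$)}: let $U(\xi)=(1+\xi)_+$. For every $\zeta\in C_c^1(\R\times\R^d)$ and $V>0$, as $t\to\infty$,
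\[
\frac1t\iint\zeta\Big(\frac{x_1}t,v\Big)f\,dx\,dv\to\int_\R\zeta\big(\xi,U(\xi)e_1\big)e^{-U(\xi)}d\xi,\qquad
\frac1t\iint_{v_1>V}f\,dx\,dv\to e^{-V}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $d=1$, the function $f(1+t/\lambda,x/\lambda,v)$ solves the system with Debye length $\lambda$, and this scaling preserves the step datum. Theorem \ref{thm:main} thus also gives the quasineutral limit $\lambda\to0$ for cold Riemann data with vacuum, for all positive times.
\end{remark}

\begin{remark}
For $\kappa>0$ we prove closeness to the cold wave, but do not identify an exact limit. We do not claim that the logarithmic rate is optimal. The estimate is also too coarse to locate the ion front, whose predicted speed is $2\log t$ to leading order \cite{Mora}.
\end{remark}

\subsubsection*{Proof strategy for Theorem \ref{thm:main}} There are three steps.

\medskip
$\bullet$ {\bf A separate profile for the electrons.} As in \cite{CKS}, the electrons are measured by the relative entropy of their density, a quantity that appears earlier in \cite{HK}. They cannot be compared with $\bar\rho$. In vacuum, $\Phi''=e^\Phi$ forces $n\sim2x_1^{-2}$, and then $\int P(n|\bar\rho)=\infty$. The profile \eqref{w} has this algebraic decay. Up to an explicit error, $\cH$ equals the energy plus a linear functional of $(\rho,j)$, so its evolution follows from \eqref{balance} alone. In particular, we do not need the electron velocity field constructed in \cite{CKS}.

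\medskip
$\bullet$ {\bf A critical Gr\"onwall inequality.} In gas dynamics, a rarefaction contributes to the relative energy with a good sign \cite{DiP,FK}. The electric field destroys this sign, because it is under tension along its own direction. Up to lower order terms, we find
\[
t\,\cH'\le\frac12\int_{x_1>-t}|\p_1\Phi|^2dx\le\cH .
\]
This gives only $\cH=O(t)$, which says nothing about convergence.

\medskip
$\bullet$ {\bf Control of the longitudinal field.} The second inequality above is nearly an equality only if almost all of $\cH$ is stored in $\p_1\Phi$. We show that $\rho\ge0$ rules this out when $\cH$ is comparable to $t$. In terms of
\begin{equation}\label{D}
\cD=\int_\Omega\Big(P(n|\bar n)+\frac12|\nabla'\Phi|^2\Big)dx ,
\end{equation}
the longitudinal field energy in the fan is at most $C(\sqrt{t\cD}+\cD+1)$. We prove this on each plane $x_1=s$, by placing ion-free solutions below $\Phi$ on both sides. The argument is related to the sign theorems for forces in Thomas--Fermi and Poisson--Boltzmann theory \cite{BL,Neu}, and the barriers solve a second order evolution equation of the type studied in \cite{Brz}. The outcome, for small $y=\cH/t$, is essentially $ty'\le-cy^2+C\kappa$.

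\subsection{Main result II: global existence}

Weak solutions of \eqref{VP} with finite mass were constructed in \cite{Bou,GPI}. Here the mass is infinite and the potential is unbounded, so we supply an existence theorem.

\begin{theorem}\label{thm:ex}
Let $f_{\rm in}\ge0$ have a locally finite density $\rho_{\rm in}$. Assume that, for some $L>0$,
\[
\rho_{\rm in}=1\ \text{ for }x_1<-L,\qquad \rho_{\rm in}=0\ \text{ for }x_1>L,\qquad \int_{x_1\le L}\cK(f_{\rm in}|1,0)\,dx<\infty .
\]
Suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $d\le3$, with $f_{\rm in}\le C$ if $\kappa>0$, and $f_{\rm in}\le C(1+x_1^2)$ if $\kappa=0$;
\item $d=1$, $\kappa=0$, and $f_{\rm in}$ is a measure.
\end{enumerate}
Then there is a finite-energy solution with $f(1)=f_{\rm in}$. In case {\rm(a)}, it solves \eqref{VP} in distributions. In case {\rm(b)}, it solves \eqref{VP} with the force replaced by a function that lies between the one-sided limits of $-\p_x\Phi$.
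\end{theorem}

\begin{remark}
In case (b), the force differs from $-\p_x\Phi$ only at atoms of $\rho(t)$; some such convention is needed for measure solutions \cite{ZM}. This case contains the cold step datum. Case (a) contains the warm step data, for which the proof bounds $H_*$ uniformly in $\kappa$. With $\kappa=0$, it contains three-dimensional data without symmetry, for example Maxwellians whose temperature decays like $|x_1|^{-4/3}$ in the reservoir.
\end{remark}

\subsubsection*{Proof strategy for Theorem \ref{thm:ex}} We reflect the data onto a long torus and mollify the field twice, as in \cite{Hor,GPI,CKS}. The energy \eqref{energy} is not bounded below. We therefore take our uniform bounds from a modulated energy with a stationary profile, together with a spatial moment.

\subsection{Organization of the paper}
Section \ref{sec:main} proves \eqref{main}, and Section \ref{sec:ex} proves Theorem \ref{thm:ex}. Statements (i)--(iii) of Theorem \ref{thm:main} are deduced in Appendix \ref{app}.

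\section{Convergence to the self-similar wave}\label{sec:main}

In this section, $c$ and $C$ depend only on $d$ and $\ell$. For $p\ge0$, $q>0$, $\lambda\ge0$ and $0<\delta\le1$, we have
\begin{equation}\label{elem}
\lambda p\le P(p|q)+q(e^\lambda-1),\qquad
|p-q|\le\delta q+\frac C\delta P(p|q),\qquad
q\min\Big\{\log^2\frac pq,1\Big\}\le CP(p|q).
\end{equation}
The first is Young's inequality. The other two follow from $P(z|1)\ge c\min\{|z-1|,|z-1|^2\}$. Taking $\lambda=|v-be_1|^2/4\kappa$ in the first gives
\begin{equation}\label{kin}
\int|v-be_1|^2f\,dv\le4\cK(f|\sigma,b)+C\kappa\sigma ,
\end{equation}
which is trivial for $\kappa=0$.

\subsection{The auxiliary electron profile}

Direct integration shows that, for $t\ge1$,
\begin{equation}\label{prof}
0\le\p_1w\le\frac1t,\qquad \int|\nabla w|^2=\frac{2+2\log t}t\le2,\qquad
\int(\bar n-\bar\rho)=\frac1t,\qquad \int_{u>u_*}\bar n=\frac2t,\qquad \int_{x_1>-t}\bar\rho=t .
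\end{equation}
We need Gauss's law with test functions that do not decay.

\begin{lemma}\label{lem:gauss}
Let $(f,\Phi)$ satisfy $\eqref{VP}_2$ and \eqref{mom}. Let $\chi=\chi(x_1)\ge0$ be Lipschitz, with $\chi'\in L^2(\R)$ and $\chi=0$ near $-\infty$. Then $\chi n$ is integrable, and
\[
\int\chi\rho=\int\chi n+\int\chi'\,\p_1\Phi .
\]
\end{lemma}

\begin{proof}
Test the equation with $\chi(x_1)\beta(x_1/N)$, where $\beta$ is smooth and nonincreasing, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. Since $\chi=O(\sqrt{x_1})$ at infinity, the term containing $\beta'$ is $O(\|\nabla\Phi\|_{L^2(x_1>N)})$. Let $N\to\infty$ and use monotone convergence.
\end{proof}

Define
\[
\cI(t)=\int_\Omega\Big[\Big(\frac{u^2}2+(1+\kappa)u\Big)\rho-uj_1\Big]dx ,
\]
which is finite by \eqref{mom}.

\begin{lemma}\label{lem:id}
For every state and every $t\ge1$, we have $\cH=\cE+\cI+(2+\log t)/t$.
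\end{lemma}

\begin{proof}
For any real $z$ and $b$,
\begin{equation}\label{alg}
\begin{aligned}
\cK(f|e^{-z},b)&=\cK(f|1,0)+\Big(\frac{b^2}2+\kappa z\Big)\rho-bj_1+\kappa(e^{-z}-1),\\
P(n|e^{-z})&=P(n|1)+zn+e^{-z}-1 .
\end{aligned}
\end{equation}
Use the first line with $z=b=u$ and the second with $z=w$. By Lemma \ref{lem:gauss}, $\int(\nabla w\cdot\nabla\Phi+wn)=\int w\rho$. Hence
\[
\cH=\cE+\cI+\frac12\int|\nabla w|^2+\int(\bar n-\bar\rho)+(1+\kappa)\int(\bar\rho-\mathbf 1_{x_1<0}).
\]
The last integral vanishes, and the other two are given by \eqref{prof}.
\end{proof}

\subsection{Evolution of the modulated energy}

Since the energy is only assumed to be bounded, we work with
\[
\cG(t)=\sup_{t'\ge1}\cE(t')+2+\cI(t).
\]
By Lemma \ref{lem:id}, $0\le\cH\le\cG$ and $\cG(1)=H_*<\infty$.

\begin{lemma}\label{lem:evol}
The function $\cG$ is locally Lipschitz, and for almost every $t$,
\begin{equation}\label{evol}
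t\,\cG'\le\frac12\int_{x_1>-t}|\p_1\Phi|^2+\frac14\cD+C\big(\sqrt{\cG}+1+\kappa t\big).
\end{equation}
\end{lemma}

\begin{proof}
We test the mass equation with $u^2/2+(1+\kappa)u$, and the first component of the momentum equation with $-u$. Denote the $(1,1)$ entry of the momentum flux by
\[
S=\int v_1^2f\,dv+\mathsf R_{11}+n+\frac12|\nabla'\Phi|^2-\frac12|\p_1\Phi|^2 .
\]
By Definition \ref{def} and Lemma \ref{lem:gauss}, $S$ has finite mass on each $\{x_1>a\}$, locally uniformly in time.

To justify the test functions, multiply them by $\beta(x_1/N)$. The error is at most $C\int_{x_1>N}(x_1|j|+|S|)$, whose time integral tends to zero. To treat the corner at $x_1=-t$, convolve them in $x_1$ with a mollifier supported in $(0,\eta)$. As $\eta\to0$, their derivatives converge at every point, with limit zero on $\{x_1\le-t\}$, so dominated convergence applies.

In the fan, $\p_1u=1/t$ and $\p_tu=-(u-1)/t$. Thus $\cI$ is locally Lipschitz, and
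\begin{align*}
t\,\cI'&=\int_{x_1>-t}\Big[(u+1+\kappa)\big(j_1-(u-1)\rho\big)+(u-1)j_1-S\Big]\\
&=\int_{x_1>-t}\Big[(1+\kappa)\rho-n-\mathsf R_{11}+\frac12|\p_1\Phi|^2-\frac12|\nabla'\Phi|^2\Big]
+\iint_{x_1>-t}\big[\kappa(v_1-u)-(v_1-u)^2\big]f\\
&\le\int_{x_1>-t}\Big[(1+2\kappa)\rho-n+\frac12|\p_1\Phi|^2\Big].
\end{align*}

It remains to bound the charge. Let $\Sigma=\{-t-1<x_1<-t\}$. Apply Lemma \ref{lem:gauss} to the function $\chi$ that rises linearly from $0$ to $1$ across $\Sigma$. Since $w=0$ on $\Sigma$, we obtain $\int_{x_1>-t}\rho\le\int_{x_1>-t-1}n+\sqrt{2\cH}$. Therefore
\[
\int_{x_1>-t}\big[(1+2\kappa)\rho-n\big]\le3\int_\Sigma n+2\kappa\int_{x_1>-t}n+3\sqrt{2\cG}.
\]
By the first inequality in \eqref{elem} with $\lambda=12$, and by \eqref{prof}, the two integrals on the right contribute at most $\frac14\cD+C(1+\kappa t)$.
\end{proof}

\subsection{Control of the longitudinal field}

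Time is fixed in this subsection. Write $\av{\cdot}$ for the average over $\T^{d-1}$, and $\|\cdot\|$ for the norm of $X=L^2(\T^{d-1})$. If $d=1$, then $X=\R$. We regard $\Phi$ as a curve $s\mapsto\Phi(s)=\Phi(s,\cdot)$ in $H^1_{\rm loc}(\R;X)$, which is continuous and almost everywhere differentiable. The functional
\[
W(g)=\Big\langle\frac12|\nabla'g|^2+e^g\Big\rangle\in[0,\infty]
\]
is convex and lower semicontinuous on $X$.

\begin{lemma}\label{lem:barrier}
Let $\Phi\in H^1_{\rm loc}(\Omega)$ satisfy $e^\Phi\in L^1_{\rm loc}$ and $\Delta\Phi\le e^\Phi$. Let $s$ be a point of differentiability, and put $g_0=\Phi(s)$. Let $r>0$, let $g\in X$ satisfy $g\le\Phi(s+r)$, and put $\overline W=\max\{W(g_0),W(g)\}$. Then for every $a>0$,
\begin{equation}\label{barrier}
\|(\p_1\Phi(s))_-\|^2\le\frac2{r^2}\|g-g_0\|^2+8(\overline W-a)+8a\|g_0-\log a\|+4a^2r^2 .
\end{equation}
The same bound holds for the positive part $(\p_1\Phi(s))_+$ if $g\le\Phi(s-r)$.
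\end{lemma}

\begin{proof}
The second statement follows from the first by reflection. We may assume $\overline W<\infty$. Consider
\[
J[\gamma]=\int_0^r\Big(\frac12\|\gamma'\|^2+W(\gamma)\Big)d\sigma
\]
on curves $\gamma\in H^1(0,r;X)$ with $\gamma(0)=g_0$ and $\gamma(r)=g$. The direct method gives a minimizer $\gamma$, which is unique by strict convexity. Comparison with the straight segment gives
\begin{equation}\label{seg}
J[\gamma]\le\frac{\|g-g_0\|^2}{2r}+r\overline W .
\end{equation}

\textbf{Step I: $\gamma$ lies below $\Phi$.} Write $\Phi$ for the curve $\Phi(s+\cdot)$. The function $\varphi=(\gamma-\Phi)_+$ belongs to $H^1_0((0,r)\times\T^{d-1})$. The inequality $\Delta\Phi\le e^\Phi$ gives $\int(\nabla\Phi\cdot\nabla\varphi+e^\Phi\varphi)\ge0$. Indeed, this holds for $\min\{\varphi,N\}$ by bounded smooth approximation, and then for $\varphi$ by monotone convergence. By convexity, $J[\max\{\Phi,\gamma\}]\ge J[\Phi]$. Since
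\[
J[\max\{\Phi,\gamma\}]+J[\min\{\Phi,\gamma\}]=J[\Phi]+J[\gamma],
\]
we get $J[\min\{\Phi,\gamma\}]\le J[\gamma]$. The curve $\min\{\Phi,\gamma\}$ has the same endpoints as $\gamma$. By uniqueness, $\gamma\le\Phi$.

\textbf{Step II: the speed of $\gamma$.} The projection of $X$ onto the closed convex set $\{W\le\overline W\}$ is $1$-Lipschitz, does not increase $W$, and fixes $g_0$ and $g$. By uniqueness it fixes $\gamma$, so $W(\gamma)\le\overline W$.

Next, reparametrize $\gamma$ by $\sigma\mapsto\sigma+\eta\chi(\sigma)$ with $\chi\in C_c^\infty(0,r)$, and differentiate $J$ at $\eta=0$. This shows that $\frac12\|\gamma'\|^2-W(\gamma)$ is almost everywhere constant. The constant equals its mean value, which is $\frac1rJ[\gamma]-\frac2r\int_0^rW(\gamma)$. Hence $p=\operatorname{ess\,sup}\|\gamma'\|$ is finite, and by \eqref{seg},
\[
\frac{p^2}2\le\frac{\|g-g_0\|^2}{2r^2}+2\overline W-\frac2r\int_0^rW(\gamma)\,d\sigma .
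\]
From $e^z\ge a(1+z-\log a)$ we obtain $W(\gamma(\sigma))\ge a-a\|g_0-\log a\|-a\sigma p$. Therefore
\[
\frac{p^2}2\le\frac{\|g-g_0\|^2}{2r^2}+2(\overline W-a)+2a\|g_0-\log a\|+arp .
\]
Since $arp\le p^2/4+a^2r^2$, the right-hand side of \eqref{barrier} is an upper bound for $p^2$.

Finally, Step I gives $\|(\Phi(s+\sigma)-g_0)_-\|\le\|\gamma(\sigma)-g_0\|\le\sigma p$. Divide by $\sigma$ and let $\sigma\to0$.
\end{proof}

\begin{proposition}\label{prop:field}
For every state and every $t\ge1$,
\begin{equation}\label{field}
\int_{x_1>-t}|\p_1\Phi|^2\,dx\le C\big(\sqrt{t\cD}+\cD+1\big).
\end{equation}
\end{proposition}

\begin{proof}
Since $\rho\ge0$, Lemma \ref{lem:barrier} applies. Put
\[
\psi=\Phi+w=\log(n/\bar n),\qquad D(s)=\Big\langle P(n|\bar n)+\frac12|\nabla'\Phi|^2\Big\rangle(s),
\]
so that $\int_\R D=\cD$. The Poincar\'e inequality on $\T^{d-1}$ gives $\|\psi-\av\psi\|^2\le CD$. We also have $\min\{|\av\psi|,1\}\le\min\{|\psi|,1\}+|\psi-\av\psi|$ and $\bar n\le1$. With \eqref{elem}, this yields
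\begin{equation}\label{mean}
\bar n\min\{\av\psi^2,1\}\le CD,\qquad W(\Phi(s))\le C\big(\bar n(s)+D(s)\big).
\end{equation}

\textbf{Step I: a bound on almost every plane.} Let $a\to0$ in \eqref{barrier}. Since $D$ is integrable, there are $r_i\to\infty$ with $D(s\pm r_i)\to0$. Choose $g=\Phi(s\pm r_i)-\sqrt{r_i}$. Then $W(g)\to0$, and $\|g-g_0\|\le\sqrt{r_i}\,(\|\nabla\Phi\|_{L^2(\Omega)}+1)$. Adding the bounds for the two signs and letting $i\to\infty$, we find
\begin{equation}\label{crude}
\|\p_1\Phi(s)\|^2\le16W(\Phi(s))\le C\big(\bar n(s)+D(s)\big)\qquad\text{for almost every }s .
\end{equation}

\textbf{Step II: a better bound behind the front.} Fix $\delta\in(0,1]$. For $s$ in the interval $I=\{0<u<u_*\}$, set
\[
a=\bar n(s)=e^{-u(s)},\qquad r=\sqrt{\delta/a},\qquad s_\pm=s\pm r,\qquad D^*(s)=D(s_-)+D(s)+D(s_+).
\]
Then $r\le t$ and $dr/ds=r/2t\le\frac12$. Thus $ds_\pm/ds\ge\frac12$, and $\int_ID^*\le5\cD$. Also $|w(s_\pm)-w(s)|\le r/t\le1$, so $\bar n(s_\pm)$ is comparable to $a$. We claim that
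\begin{equation}\label{fine}
\|\p_1\Phi(s)\|^2\le C\big(\delta a+\delta^{-1}D^*(s)+t^{-2}\big)\qquad\text{for almost every }s\in I .
\end{equation}

Suppose first that $|\av\psi|>1$ at one of the points $s_-,s,s_+$. Then $a\le CD^*(s)$ by \eqref{mean}, and \eqref{fine} follows from \eqref{crude}.

Otherwise, \eqref{mean} and the Poincar\'e inequality give $a\|\psi(s')\|^2\le CD(s')$ at each of the three points $s'$. We apply \eqref{barrier} with $g=\Phi(s_\pm)$ and estimate its four terms.

\noindent$\bullet$ Since $r^{-2}=a/\delta$, the first term satisfies
\[
r^{-2}\|g-g_0\|^2\le\frac{3a}\delta\big(\|\psi(s_\pm)\|^2+\|\psi(s)\|^2\big)+\frac3{t^2}\le\frac C\delta D^*(s)+\frac3{t^2}.
\]
$\bullet$ For the second, note that $|\bar n(s')-a|\le Car/t\le C(\delta a+t^{-2})$. By \eqref{elem},
\[
W(\Phi(s'))-a\le D(s')+\av{|n-\bar n|}(s')+|\bar n(s')-a|\le C\big(\delta a+\delta^{-1}D^*(s)+t^{-2}\big).
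\]
$\bullet$ The third is $a\|g_0-\log a\|=a\|\psi(s)\|\le\delta a+C\delta^{-1}D(s)$.

\noindent$\bullet$ The fourth is $a^2r^2=\delta a$.

\noindent This proves \eqref{fine}.

\textbf{Step III: integration.} Integrate \eqref{fine} over $I$, which has length $2t\log t$, and integrate \eqref{crude} over $\{u>u_*\}$. By \eqref{prof},
\[
\int_{x_1>-t}|\p_1\Phi|^2\le C\big(\delta t+\delta^{-1}\cD+1\big).
\]
Taking the infimum over $\delta\in(0,1]$ gives \eqref{field}.
\end{proof}

\subsection{Final estimate and proof of Theorem \ref{thm:main}}

Let $B=\frac12\int_{x_1>-t}|\p_1\Phi|^2$. Write $\p_1\Phi=\p_1(\Phi+w)-\p_1w$. The definition of $\cH$ and \eqref{prof} give
\begin{equation}\label{triv}
B\le\cG-\cD+2\sqrt\cG+1 .
\end{equation}
Put $y=\cG/t$ and $m(y)=\min\{y,y^2\}$. For a small constant $c_0>0$, we distinguish two cases.

\noindent$\bullet$ If $\cD\ge c_0t\,m(y)$, then \eqref{triv} gives $B+\frac14\cD\le\cG-\frac34c_0t\,m(y)+2\sqrt\cG+1$.

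\noindent$\bullet$ If $\cD<c_0t\,m(y)$, then $\cD\le c_0\cG$ and $\sqrt{t\cD}\le\sqrt{c_0}\,\cG$. For $c_0$ small enough, Proposition \ref{prop:field} gives
\[
B+\tfrac14\cD\le\tfrac12\cG+C\le\cG-\tfrac12t\,m(y)+C .
\]

Insert these bounds into \eqref{evol} and use $t\cG'-\cG=t^2y'$. In both cases,
\[
ty'\le-2c\,m(y)+C\big(\sqrt{y/t}+t^{-1}+\kappa\big).
\]
By Young's inequality, $C\sqrt{y/t}\le c\,m(y)+C't^{-2/3}$. In the variable $\tau=\log t$, we conclude that
\begin{equation}\label{ode}
\frac{dy}{d\tau}\le-c\,m(y)+C\kappa+Ce^{-2\tau/3},\qquad y|_{\tau=0}=H_* .
\end{equation}

We compare $y$ with
\[
Y(\tau)=C_1\sqrt\kappa+\frac\Lambda{\tau_0+\tau},\qquad \tau_0=\max\{1,2/c\},\quad C_1=\max\{1,C/c\}.
\]
If $\Lambda\ge2/c$, then both $cY$ and $cY^2$ are at least $C\kappa+2\Lambda(\tau_0+\tau)^{-2}$. If also $\Lambda\ge C\sup_{\tau\ge0}(\tau_0+\tau)^2e^{-2\tau/3}$ and $\Lambda\ge\tau_0H_*$, then $Y$ is a supersolution of \eqref{ode}. These conditions hold for $\Lambda=C_2(1+H_*)$, with $C_2=C_2(d,\ell)$. Since $m$ is nondecreasing, $y\le Y$. As $\cH\le ty$, this proves \eqref{main}. The remaining statements are proved in Appendix \ref{app}. \qed

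\section{Global existence of finite-energy solutions}\label{sec:ex}

We now prove Theorem \ref{thm:ex}. Constants may depend on the data and on a fixed time interval $[1,T]$, but not on the index $k$.

\subsection{Regularized system}

For an integer $k>L+2$, let $\Omega_k=(-k,k)\times\T^{d-1}$. Extend $f_{\rm in}|_{\Omega_k}$ to the torus $(\R/4k\Z)\times\T^{d-1}$ by the reflection $(x_1,v_1)\mapsto(2k-x_1,-v_1)$. Functions of $x_1$ are extended in the same way, and $\int_{\Omega_k}$ means half of the integral over the torus. With a nonnegative radial mollifier $\omega_k$ supported in $\{|x|\le1/k\}$, consider
\begin{equation}\label{reg}
\p_tf_k+v\cdot\nabla_xf_k+F_k\cdot\nabla_vf_k=0,\qquad F_k=-\omega_k*\nabla\Phi_k,\qquad
-\Delta\Phi_k=\omega_k*\rho_k-n_k,\qquad n_k=e^{\Phi_k}.
\end{equation}
The elliptic equation has a unique smooth solution, obtained by convex minimization. For two densities $\rho,\tilde\rho$ of the same positive mass, monotonicity of the exponential gives
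\[
\|\nabla(\Phi-\tilde\Phi)\|_{L^2}\le\|\omega_k*(\rho-\tilde\rho)\|_{\dot H^{-1}} .
\]
So for fixed $k$ the force is bounded in $C^1$, and depends on $\rho_k$ in a Lipschitz way for the Wasserstein distance $W_1$. The contraction argument of Dobrushin \cite{Dob} gives a unique global solution, which is transported by a volume-preserving flow. By uniqueness, it keeps the reflection symmetry.

Let $\cE_k$ be the integral \eqref{energy} over $\Omega_k$. It is constant in time. Indeed, mass and entropy are conserved, and
\[
\frac d{dt}\int\Big(\frac12|\nabla\Phi_k|^2+P(n_k|1)\Big)=\int\Phi_k\,\omega_k*\p_t\rho_k=-\int F_k\cdot j_k=-\frac d{dt}\iint\frac{|v|^2}2f_k .
\]

\subsection{Uniform estimates}

We use the interpolation inequality
\begin{equation}\label{interp}
\|\rho\|_{L^q(\Sigma)}\le C\|f\|_{L^2(\Sigma\times\R^d)}^{\frac4{d+4}}\Big(\iint_{\Sigma\times\R^d}|v|^2f\Big)^{\frac d{d+4}},\qquad q=\frac{d+4}{d+2},
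\end{equation}
which follows by splitting the velocity integral at an optimal radius. For $d\le3$, $L^q_{\rm loc}$ embeds compactly in $H^{-1}_{\rm loc}$. For $d=1$, so does the space of locally finite measures.

Let $w_0=2\log(1+(x_1)_+)$ and $n_0=e^{-w_0}$. Define
\[
\cH_k^0=\int_{\Omega_k}\Big(\cK(f_k|n_0,0)+\frac12|\nabla(\Phi_k+w_0)|^2+P(n_k|n_0)\Big),\qquad
\mu_k=\int_{\Omega_k}(x_1+2)_+^2\rho_k .
\]

\begin{lemma}\label{lem:unif}
We have $\sup_k\cE_k<\infty$, and $\cH_k^0+\mu_k\le C$ on $[1,T]$. On each bounded strip, uniformly in $t\in[1,T]$, the mass and kinetic energy of $f_k$ are bounded, and $\Phi_k$ is bounded in $H^1$. In case {\rm(a)}, $f_k$ is also bounded in $L^2$ on each such strip.
\end{lemma}

\begin{proof}
\textbf{Initial energy.} The ion part of $\cE_k$ is bounded above by assumption. Testing the elliptic equation with $\Phi_k$ shows that the remaining part equals
\[
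\int_{\Omega_k}\Big((\omega_k*\rho_{\rm in})\Phi_k-\frac12|\nabla\Phi_k|^2-e^{\Phi_k}+\mathbf 1_{x_1<0}\Big).
\]
The integrand is nonpositive outside $\Sigma=\{|x_1|<L+1\}$. On $\Sigma$, the density $\omega_k*\rho_{\rm in}$ is bounded in $L^q$ in case (a), by \eqref{interp}, and in $L^1$ in case (b). Let $z$ be the mean of $\Phi_k$ over $\Sigma$. By the Poincar\'e, Sobolev and Jensen inequalities, the integral over $\Sigma$ is at most
\[
C\|\nabla\Phi_k\|_{L^2(\Sigma)}-\tfrac12\|\nabla\Phi_k\|_{L^2(\Sigma)}^2+Cz_+-|\Sigma|e^z+C\le C .
\]

\textbf{Propagation.} As in Lemma \ref{lem:id}, formulas \eqref{alg} give
\begin{equation}\label{idk}
\cH_k^0=\cE_k+\int_{\Omega_k}(\kappa w_0+\omega_k*w_0)\rho_k+c_k,\qquad c_k\to3+\kappa .
\end{equation}
Since $|\omega_k*w_0-w_0|\le\frac2k\mathbf 1_{x_1>-1}$, we obtain $\cH_k^0\le C(1+\mu_k)$. On the other hand, the characteristics and \eqref{kin} give
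\[
\mu_k'\le\mu_k+\iint_{x_1>-2}|v|^2f_k\le\mu_k+4\cH_k^0+C .
\]
Gr\"onwall's lemma bounds $\mu_k$ and $\cH_k^0$.

\textbf{Local bounds.} The kinetic energy on a strip is bounded by \eqref{kin}. The mass is bounded by testing the elliptic equation with a cutoff. The gradient $\nabla\Phi_k$ is bounded in $L^2(\Omega_k)$. The bound on $\int_{x_1<0}P(n_k|1)$ shows that $|\Phi_k|\le1$ on a subset of measure one of a fixed bounded strip. Hence $\Phi_k$ is bounded in $H^1_{\rm loc}$.

In case (a) with $\kappa>0$, the $L^2$ bound follows from $f_k\le C$. If $\kappa=0$, let $(X,V)$ denote the characteristics, with $X_1$ folded back into $[-k,k]$. Then $|X_1(t)-X_1(1)|^2\le T\int_1^T|V|^2dt'$. Since the flow preserves volume and $f_{\rm in}\le C(1+x_1^2)$,
\[
\iint_{|x_1|<A}f_k(t)^2\le C_A\iint\mathbf 1_{|X_1(t)|<A}\Big(1+T\int_1^T|V|^2dt'\Big)f_{\rm in}\le C_A\Big(1+T\int_1^T\cH_k^0\,dt'\Big).\qedhere
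\]
\end{proof}

\subsection{Passing to the limit and proof of Theorem \ref{thm:ex}}

\textbf{Step I: the distribution.} In case (a), $f_k$ and $F_k$ are locally bounded in $L^2$. In case (b), $F_k$ is locally bounded, because $\Phi_k'$ is bounded in $L^2$ and $\Phi_k''$ in $L^1_{\rm loc}$. In both cases \eqref{reg} makes $f_k$ equicontinuous in time with values in distributions. Along a subsequence, $f_k(t)\rightharpoonup f(t)$ for every $t\ge1$, and $f$ is weakly continuous with $f(1)=f_{\rm in}$.

The kinetic energy bound gives $\rho_k(t)\rightharpoonup\rho(t)$ and $j_k(t)\rightharpoonup j(t)$, and it makes $\rho$ and $j$ weakly continuous. By the compact embeddings above, $\omega_k*\rho_k(t)\to\rho(t)$ in $H^{-1}_{\rm loc}$. Along a further subsequence, $\int v\otimes v\,f_k\,dv$ converges in space-time to $\int v\otimes v\,f\,dv+\mathsf R$, with $\mathsf R$ as in Definition \ref{def}.

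\textbf{Step II: the potential.} Fix $t$. Every subsequence of $\Phi_k(t)$ has a further subsequence that converges in $L^2_{\rm loc}$ and almost everywhere to some $\Phi$. The entropy bound makes $n_k$ locally uniformly integrable, so $n_k\to e^\Phi$ in $L^1_{\rm loc}$. Test the difference of the equations for $\Phi_k$ and $\Phi_l$ with $\chi^2(\Phi_k-\Phi_l)$, where $\chi$ is a cutoff. The exponential terms have a good sign, and the convergence in $H^1_{\rm loc}$ follows.

The limit solves $\eqref{VP}_2$ with $\nabla\Phi\in L^2(\Omega)$. Such a solution is unique. Indeed, if $\tilde\Phi$ is another, testing the difference with $\beta(|x_1|/N)\tanh(\Phi-\tilde\Phi)$ gives
\[
\int\beta(|x_1|/N)\,(e^\Phi-e^{\tilde\Phi})\tanh(\Phi-\tilde\Phi)\le CN^{-1/2}\|\nabla(\Phi-\tilde\Phi)\|_{L^2}\to0 .
\]
Hence the whole sequence converges, for every $t$.

\textbf{Step III: the equations.} The mass equation passes to the limit directly. For a test field $\varphi$ supported in the interior of a strip $\Sigma$,
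\[
\int\rho_kF_k\cdot\varphi=-\int(\omega_k*\rho_k)\nabla\Phi_k\cdot\varphi+O\big(k^{-1}\|\omega_k*\rho_k\|_{L^2(\Sigma)}\|\nabla\Phi_k\|_{L^2}\big).
\]
The norm of $\omega_k*\rho_k$ is $O(k^{9/14})$ in case (a), by \eqref{interp}, and $O(k^{1/2})$ in case (b). So the error tends to zero. Moreover,
\[
(\omega_k*\rho_k)\nabla\Phi_k=\nabla\cdot\Big(\Big(n_k+\frac12|\nabla\Phi_k|^2\Big)\mathbb I-\nabla\Phi_k\otimes\nabla\Phi_k\Big).
\]
Step II and dominated convergence in time now give \eqref{balance}.

In case (a), $f_k$ converges weakly and $F_k$ strongly in $L^2_{\rm loc}$, so the Vlasov equation holds. In case (b), $-\Phi_k'(t)$ is the sum of a nondecreasing function and a locally uniformly convergent primitive of $-n_k$. Therefore, if $x_k\to x$, all limit points of $F_k(t,x_k)$ lie between the one-sided limits of $-\p_x\Phi(t)$ at $x$. It follows that any weak limit of $F_kf_k$ has the form $Ff$, with $F$ between these limits.

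\textbf{Step IV: the energy.} Define $\cH^0$ like $\cH_k^0$, using $(f,\Phi)$ and $\Omega$. Its terms are nonnegative and lower semicontinuous, so $\cH^0(t)\le\liminf\cH_k^0(t)$. The bounds \eqref{mom} are inherited from Lemma \ref{lem:unif}. The bound on $\mu_k$ also gives
\[
\int_{\Omega_k}(\kappa w_0+\omega_k*w_0)\rho_k\to(1+\kappa)\int_\Omega w_0\rho .
\]
By \eqref{alg} and Lemma \ref{lem:gauss}, the density in \eqref{energy} is integrable, and
\[
\cH^0=\cE+(1+\kappa)\int_\Omega w_0\rho+3+\kappa .
\]
Comparing with \eqref{idk}, we get $\cE(t)\le\sup_k\cE_k<\infty$ for all $t\ge1$. Thus $(f,\Phi)$ is a finite-energy solution. \qed

\appendix

\section{Quantitative error estimates}\label{app}

We deduce statements (i)--(iii) of Theorem \ref{thm:main}. By \eqref{main}, $\cH\le Ct\varepsilon$, where $1/t\le\varepsilon\le2$.

\subsection{Electron density and electric field}
Use the second inequality in \eqref{elem} with $\delta=\sqrt{\varepsilon/2}$, together with \eqref{prof}:
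\[
\int_{x_1>-At}|n-\bar\rho|\le2\delta At+\frac C\delta\cH+\frac1t\le Ct\sqrt\varepsilon .
\]
Also $\|\nabla\Phi\|_{L^2}^2\le4\cH+2\|\nabla w\|_{L^2}^2\le Ct\varepsilon$. This proves (i).

\subsection{Ion velocity and density}
By \eqref{kin},
\[
\iint_{x_1>-At}|v-ue_1|^2f\le4\cH+C\kappa At\le Ct\varepsilon .
\]
Lemma \ref{lem:gauss}, applied to the positive and negative parts of $\zeta(x_1/t)$, gives
\[
\Big|\int\zeta\Big(\frac{x_1}t\Big)(\rho-n)\Big|\le t^{-1/2}\|\zeta'\|_{L^2}\|\nabla\Phi\|_{L^2}\le C_\zeta\sqrt\varepsilon .
\]
Combined with (i), this proves (ii).

\subsection{The cold case}
Let $\kappa=0$. Then $\iint|v-ue_1|^2f\le2\cH=o(t)$, where the integral is over the whole phase space. By (ii), $\rho$ has mass $O(t)$ on $\{x_1>-At\}$. By the Cauchy--Schwarz inequality, replacing $\zeta(x_1/t,v)$ by $\zeta(x_1/t,ue_1)$ changes $\iint\zeta f$ by $o(t)$. The first limit in (iii) now follows from (ii).

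For the second, approximate an indicator function from above and below in (ii). This gives $t^{-1}\int_{u>V}\rho\to e^{-V}$ for every $V>0$. For $0<\eta<V$, the set $\{|v_1-u|>\eta\}$ has $f$-measure at most $2\cH/\eta^2=o(t)$. Hence
\[
\int_{u>V+\eta}\rho-o(t)\le\iint_{v_1>V}f\le\int_{u>V-\eta}\rho+o(t).
\]
Divide by $t$, let $t\to\infty$, and then let $\eta\to0$. \qed

\end{document}
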